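\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\weak}{\underset{n\to\infty}{\rightsquigarrow}}
\renewcommand{\leq}{\leqslant}
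\renewcommand{\geq}{\geqslant}

\title[Spectrum of polynomials in random matrices]{On the spectrum of polynomials in random matrices with finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study arbitrary sums and products of independent matrices $M+KXL/\sqrt n$ and of their adjoints, where $M,K,L$ are deterministic and $X$ is an i.i.d.\ or a Wigner matrix. The entries have mean zero and variance one, and they may be discrete. We prove that the empirical spectral measure is almost surely asymptotic to the Brown measure of the corresponding free operator. The only further condition on the entries is a reality condition, which arises when a matrix with entries on a line occurs together with its adjoint. In particular, Brown measure convergence holds for every $*$-polynomial in i.i.d.\ matrices and for every polynomial in real Wigner matrices, with no density and no moment beyond the second.
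\end{abstract}

\maketitle

\section{Introduction}

Let us first fix the notation. Given an $n\times n$ complex matrix $A$ with eigenvalues $\lambda_1,\dots,\lambda_n$ and singular values $s_1(A)\geq\dots\geq s_n(A)$, we put
$$
\mu_A=\frac1n\sum_{i=1}^n\delta_{\lambda_i},\qquad \nu_A=\frac1n\sum_{i=1}^n\delta_{s_i(A)}.
$$
If $A$ lies in a von Neumann algebra with a faithful normal tracial state, $\nu_A$ is the spectral distribution of $(A^*A)^{1/2}$ and $\mu_A$ is the \emph{Brown measure} \cite{Brown}, that is, the probability measure characterized by
\begin{equation}\label{eq:brown}
\int\ln|z-\lambda|\,d\mu_A(\lambda)=\int\ln x\,d\nu_{A-z}(x),\qquad z\in\dC.
\end{equation}
The two definitions agree for matrices. We write $\mu_n-\mu_n'\weak0$ when $\int f\,d\mu_n-\int f\,d\mu'_n\to0$ for all bounded continuous $f$.

Let $X_1,\dots,X_d$ be independent $n\times n$ random matrices. Each of them is of one of two kinds. An \emph{i.i.d.\ matrix} has i.i.d.\ complex entries of mean $0$ and variance $1$. A \emph{Wigner matrix} is hermitian, with such entries above the diagonal and, independently, i.i.d.\ real diagonal entries with a finite second moment. The laws of the entries may depend on $j$ but not on $n$, and matrices of different sizes are coupled arbitrarily. We set
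$$
Y_j=M_j+K_jX_jL_j/\sqrt n,
$$
where $M_j,K_j,L_j$ are deterministic, with $M_j=M_j^*$ and $L_j=K_j^*$ if $X_j$ is a Wigner matrix. We assume throughout that $K_j,L_j$ are invertible and that, for some $\alpha,\Gamma>0$ and all $n$,
\begin{equation}\tag{H}
\int x^\alpha\,d\nu_A\leq\Gamma\qquad\text{for }A\in\{M_j,K_j,K_j^{-1},L_j,L_j^{-1}\}.
\end{equation}
The free model is $\sY_j=M_j+K_j\sX_jL_j$. Here $\sX_1,\dots,\sX_d$ are free from each other and from $M_n(\dC)$, and $\sX_j$ is standard circular if $X_j$ is i.i.d.\ and standard semicircular if $X_j$ is Wigner.

It is convenient to index the $Y_j$ and their adjoints by a set $\cL$ of \emph{letters}, made of the symbols $j$ and $j^*$, with $j^*=j$ in the Wigner case. We put $X_{\ell^*}=X_\ell^*$, $M_{\ell^*}=M_\ell^*$ and $K_{\ell^*}=L_\ell^*$, so that $Y_{\ell^*}=Y_\ell^*$. A \emph{polynomial} is a non-commutative polynomial in the letters, with complex coefficients independent of $n$. We shall use the following condition on a polynomial.
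\begin{itemize}
\item[(R)] If both $\ell$ and $\ell^*$ occur, then either the law of the off-diagonal entries of $X_\ell$ is not carried by a line, or $X_\ell,M_\ell,K_\ell,L_\ell$ are real.
\end{itemize}
This condition is void for polynomials in i.i.d.\ matrices without adjoints.

\begin{thm}[Universality of sums and products]\label{th:main}
If the polynomial $p$ satisfies {\rm(R)}, then almost surely (a.s.)
$$
\mu_{p(Y)}-\mu_{p(\sY)}\weak0.
$$
\end{thm}

Without deformation the free model does not depend on $n$, and we obtain the following.

\begin{cor}[Brown measure law]\label{cor:brown}
Suppose that each Wigner matrix among the $X_j$ is real or has an off-diagonal law which is not carried by a line. Nothing more is asked of the i.i.d.\ matrices. Then, for every polynomial $p$, a.s.
$$
\mu_{p(X/\sqrt n)}\weak\mu_{p(\sX)}.
$$
\end{cor}

The method also applies to generalized eigenvalues. Let $Y^G$ denote the model in which each $X_j$ is a complex Ginibre or a GUE matrix, according to its kind.

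\begin{cor}[Generalized eigenvalues]\label{cor:quot}
Let $p,q$ be polynomials whose letters, taken together, satisfy {\rm(R)}. Suppose that $q$ is non-zero for some substitution of real numbers for the $Y_j$. Then $q(Y)$ is invertible with probability tending to $1$, and in probability
$$
\mu_{q(Y)^{-1}p(Y)}-\mu_{q(Y^G)^{-1}p(Y^G)}\weak0.
$$
\end{cor}

These results rest on the next estimate. The notation $n\gg1$ stands for all sufficiently large $n$.

\begin{thm}[Smallest singular value]\label{th:small}
If $p$ satisfies {\rm(R)}, there is $c>0$ with the following property. For $m=1$ and every $z_1\neq p(0)$, and for every $m\geq2$ and almost all (a.a.) $(z_1,\dots,z_m)\in\dC^m$, there is $C$ such that, for $n\gg1$,
$$
\dP\Big(\max_{i\leq m}s_n(p(Y)-z_i)<n^{-C}\Big)\leq n^{-cm}.
$$
\end{thm}

The case $d=1$, $p(Y)=Y_1$ of Theorem \ref{th:main} is the setting of Bordenave \cite[Theorem 4]{B}, who extended the universality principle of Tao and Vu \cite{TV}. Assumption (H) is his moment condition together with an upper bound on $K$ and $L$. That bound is not listed in \cite{B}, but something of the kind is needed, as $K=nI$ shows. Products of independent matrices, and certain sums of products, were treated in \cite{GT,OS,KT}. For general polynomials, convergence to the Brown measure was conjectured by Belinschi, \'Sniady and Speicher \cite[Section 7]{BSS}. Cook, Guionnet and Husson \cite{CGH} proved it for quadratic polynomials in Ginibre matrices. Han \cite{Han1} reached all degrees, without adjoints, for entries with a bounded planar density and all moments, and asked about Bernoulli entries. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} obtained a.s.\ convergence for GUE matrices. The closest earlier result is due to Han \cite{Han2}: convergence in probability for undeformed i.i.d.\ and Wigner matrices, with adjoints, when the entries have a bounded density and a moment of order $2+\varepsilon$. Corollary \ref{cor:brown} removes the density and the extra moment and gives a.s.\ convergence, while Theorem \ref{th:main} also allows unbounded deformations.

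Some questions remain. We do not know whether (R) can be dropped. It excludes, for instance, a real matrix with a complex deformation occurring together with its adjoint, and Wigner matrices with entries on a non-real line. Corollary \ref{cor:quot} is proved only in probability.

We take from \cite{Han1} the reduction to irreducible linear pencils, and the idea that irreducibility makes certain linear systems overdetermined. As in \cite{Han2}, the inverse of a pencil is controlled by the gradient of its determinant, and the transposed pencil is adjoined to handle real entries. The covering and small ball arguments of these papers need a density, and we replace them by three others. Intermediate singular values are counted through the noise stability of polynomial threshold functions. This count yields a delocalization property of the solutions of a pencil, which passes to all the derivatives of its determinant and makes decoupling possible. Finally, the resulting bound $n^{-c}$ is not summable, so we test $m$ values of $z$ at once. This is enough for a.s.\ convergence and avoids inverse Littlewood--Offord theory.

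\section{Proof of Theorem \ref{th:small}}

\subsection{Linear pencils}

The positive constants $C,c$ may change from line to line. They may depend on the laws of the entries and on fixed coefficients. They do not depend on $n$, and they depend on the deterministic matrices only through $\alpha$ and $\Gamma$. The same goes for the thresholds implicit in $n\gg1$.

A statement containing a factor $n^{\pm C}$ holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, the exponent $C$ can be chosen so that it has probability at least $1-n^{-D}$ for $n\gg1$. Polynomially many such statements with uniform constants hold simultaneously w.o.p. By (H) and Markov's inequality, w.o.p.\ all the $X_\ell,M_\ell,K_\ell^{\pm1},L_\ell^{\pm1}$ have norm at most $n^C$.

Let $\xi$ be an off-diagonal entry, $\xi'$ an independent copy and $\delta=\xi-\xi'$. By compactness there is $c_0>0$ such that, for all $w\in\dC$,
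\begin{gather}
\dP(|\xi-w|\leq c_0)\leq1-c_0,\label{eq:nd1}\\
\dP\big(|\delta|\leq1/c_0,\ |\delta w+\bar\delta w'|\geq c_0|w|\big)\geq c_0.\label{eq:nd2}
\end{gather}
In \eqref{eq:nd2} we take $w'=0$ in general, and any $w'\in\dC$ if $\xi$ is not carried by a line.

For a possibly rectangular matrix $R$, let $N(R,\eta)$ be the number of eigenvalues of $R^*R$ in $[0,\eta^2]$. The independent entries can be grouped into $dn$ rows or half-rows. Suppose that changing one group changes $R$ by a matrix of bounded rank, as will always be the case. Then interlacing and McDiarmid's inequality give, for $\varphi$ of total variation at most $1$,
\begin{equation}\label{eq:conc}
\dP\big(|\tr\varphi(|R|)-\dE\tr\varphi(|R|)|\geq t\big)\leq2e^{-ct^2/n},\qquad |R|=(R^*R)^{1/2}.
\end{equation}

A \emph{pencil} of size $k$ is a tuple $(a_\ell)_{\ell\in\cL}$ in $M_k(\dC)$, which we also view as the random matrix
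$$
T=I+\sum_{\ell\in\cL}a_\ell\otimes Y_\ell .
$$
The letter $\ell$ \emph{occurs} if $a_\ell\neq0$, which gives a meaning to (R). Two pencils are \emph{similar} if their tuples are conjugate. A pencil is \emph{irreducible} if its tuple is non-zero and has no non-trivial invariant subspace. Every pencil is similar to a block triangular one whose diagonal blocks are irreducible or equal to $I_n$. The irreducible blocks are its \emph{factors}. The adjoint $T^*$ is the pencil with coefficients $a_{\ell^*}^*$. We denote by $T^\top$ the pencil with coefficients $a_{\ell^*}^\top$. It is the transposed matrix when the $Y_\ell$ which occur are real.

Let $g\in\dC^n$ with $g_u=0$. Adding $g$ to row $u$ of $X_\ell/\sqrt n$, and hence $\bar g$ to column $u$ of $X_{\ell^*}/\sqrt n$, adds to $T$ the matrix
\begin{equation}\label{eq:Delta}
\Delta(g)=a_\ell\otimes K_\ell e_ug^\top L_\ell+a_{\ell^*}\otimes L_\ell^*\bar ge_u^*K_\ell^*,
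\end{equation}
of rank at most $2k$. This holds for both kinds of matrices.

\begin{lem}[Linearization]\label{le:lin}
For $z\neq p(0)$ there is a pencil $T_z$, of size independent of $z$ and involving only the letters of $p$, such that
$$
N\big(p(Y)-z,\,|p(0)-z|\eta\big)\leq N(T_z,\eta),\qquad\eta\geq0.
$$
A given irreducible pencil is similar to a factor of $T_z$ for only finitely many $z$.
\end{lem}

\begin{proof}
Write $p=\sum_wp_ww$. Index the blocks by the words in the letters of $p$ of length less than $\max(1,\deg p)$, and set
$$
(T_zx)_{\ell w}=x_{\ell w}-Y_\ell x_w,\qquad(T_zx)_\emptyset=x_\emptyset+(p(0)-z)^{-1}\sum_{\ell,w}p_{\ell w}Y_\ell x_w.
$$
The vector $x=(w(Y)x_\emptyset)_w$ has norm at least $\|x_\emptyset\|$, and its image has the single non-zero component $(p(Y)-z)x_\emptyset/(p(0)-z)$. This proves the inequality.

By a Schur complement, $\det T_z=\det((p(Y)-z)/(p(0)-z))$, whatever square matrices are substituted for the letters. Let $(a_\ell)$ be irreducible. By Burnside's theorem some product $a_{\ell_1}\cdots a_{\ell_r}$, $r\geq1$, has non-zero trace. For $Z_\ell=\sum_{t:\ell_t=\ell}e_te_{t+1}^*$, with $t\in\mathbb Z/r\mathbb Z$, the $r$-th power of $\sum a_\ell\otimes Z_\ell$ has non-zero trace. After rescaling $Z$, the matrix $I+\sum a_\ell\otimes Z_\ell$ is therefore singular. If $(a_\ell)$ is similar to a factor of $T_z$, then $z$ is an eigenvalue of $p(Z)$.
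\end{proof}

\subsection{Intermediate singular values}

Let $\omega$ be uniform on $\{-1,1\}^N$, and let $\omega'$ be obtained from it by changing each sign independently with probability $\varepsilon$. We need the following theorem of Diakonikolas, Raghavendra, Servedio and Tan, and of Harsha, Klivans and Meka.

\begin{thm}[Noise sensitivity, \cite{DRST,HKM}]\label{th:ns}
For every real polynomial $f$ of degree at most $m$, we have $\dP(f(\omega)f(\omega')<0)\leq C\varepsilon^c$, where $C,c>0$ depend only on $m$.
\end{thm}

\begin{lem}[Stability]\label{le:stab}
Let the matrix $R(\omega)$ be an affine function of $\omega\in\dR^N$ such that $R(\omega)-R(0)$ always has rank at most $m$. Let $\eta>0$ and $P=\eta^2(R^*R+\eta^2)^{-1}$. Then $\dE\|P(\omega)-P(\omega')\|\leq C\varepsilon^c$, where $C,c$ depend only on $m$.
\end{lem}

\begin{proof}
The matrix $P$ is the upper left block of the orthogonal projection onto the range of $\binom{\eta I}{R}$. Let $F(\omega)\neq0$ be the vector of the maximal minors of $\binom{\eta I}{R}$. It has degree at most $m$ on every line through the origin, so it is a polynomial of degree at most $m$. Let $\theta_i$ be the principal angles between the ranges at $\omega$ and $\omega'$, and let $\vartheta$ be the angle between the two hermitian matrices $FF^*$. Then $\cos\vartheta=\prod_i\cos^2\theta_i$, whence $\|P(\omega)-P(\omega')\|\leq\max_i\sin\theta_i\leq\vartheta$.

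We now use random hyperplane rounding, as in \cite{GW}. A standard gaussian linear form $\gamma$ on the real space of hermitian matrices takes opposite signs on our two matrices with probability $\vartheta/\pi$. It remains to apply Theorem \ref{th:ns} to $\gamma(FF^*)$ for each $\gamma$.
\end{proof}

The next statement is a finite dimensional counterpart of the absence of zero divisors in free probability \cite{SS,MSW}. Put $Y_0=I$ and $\cL_0=\cL\cup\{0\}$.

\begin{prop}[Intermediate singular values]\label{pr:int}
Let $(a_\ell)_{\ell\in\cL_0}$ be fixed $k'\times k$ matrices, let $\Pi$ be a deterministic matrix with orthonormal rows, and let $R=\Pi\sum_{\ell\in\cL_0}a_\ell\otimes Y_\ell$. Suppose that, for every subspace $V\subset\dC^k$, the map
$$
\Psi_V:(x_\ell)\in(V\otimes\dC^n)^{\cL_0}\longmapsto\Pi\sum_{\ell\in\cL_0}(a_\ell\otimes I)x_\ell
$$
has at least $n\dim V$ singular values not smaller than a fixed $\sigma>0$. Then
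$$
\dE N(R,\eta)\leq Cn(\eta+1/n)^c,\qquad\eta>0,
$$
with constants independent of $\Pi$. In particular, this bound holds for every pencil.
\end{prop}

\begin{proof}
For a pencil we take $a_0=I$, $\Pi=I$ and $\sigma=1$. In Steps 1 and 2 we assume that the $M_\ell,K_\ell^{\pm1},L_\ell^{\pm1}$ have norm at most $\tau\geq2$. The constants do not depend on $\tau$ or $V$.

\emph{Step 1.} Fix $V$ and $n^{-1/2}\leq\eta\leq1$. Let $R_V$ and $b_\ell$ be the restrictions of $R$ to $V\otimes\dC^n$ and of $a_\ell$ to $V$. Set
$$
P=\eta^2(R_V^*R_V+\eta^2)^{-1},\qquad Q=\eta^2(R_VR_V^*+\eta^2)^{-1},\qquad\hat Q=\Pi^*Q\Pi.
$$
Let $\langle\cdot\rangle$ be the partial trace over $\dC^n$ divided by $n$, and put $\bar P=\dE\langle P\rangle$, $\bar Q=\dE\langle\hat Q\rangle$. We claim that, for some $0<c_1\leq1$,
\begin{equation}\label{eq:orth}
\tr(\bar Pb_\ell^*\bar Qb_\ell)\leq\tau^C\eta^{2c_1},\qquad\ell\in\cL.
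\end{equation}

Fix $\ell$ and $u$, and write $K,L$ for $I\otimes K_\ell$, $I\otimes L_\ell$. Resample each off-diagonal entry in row $u$ of $X_\ell$ independently with probability $\varepsilon=\eta/2$, and denote the new matrices by primes. Then $R_V'-R_V=\Pi\Delta(g)$, with $\Delta$ as in \eqref{eq:Delta} for the coefficients $b_\ell$, and $\dE\|g\|^2\leq2\varepsilon$. Each entry can be realized as one of two independent copies, selected by a random sign. Conditioning on the copies, Lemma \ref{le:stab} gives $\dE\|P-P'\|\leq C\varepsilon^c$.

Let $D(g)=Q^{1/2}\Pi\Delta(g)P^{1/2}$, a matrix of rank at most $2k$. We have $\|Q^{1/2}R_V\|\leq\eta$, $\|R_V'P'^{1/2}\|\leq\eta$ and $\|P^{1/2}-P'^{1/2}\|\leq\|P-P'\|^{1/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:up}
\dE\|D(g)\|_\HS\leq C\eta+C\tau^2\,\dE\big(\|g\|\,\|P-P'\|^{1/2}\big)\leq C\tau^2\varepsilon^{1/2+c}.
\end{equation}

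For a lower bound, let subscripts denote blocks. Expanding the square gives, for $t\in\dC$ and $v\neq u$,
$$
\|D(te_v)\|_\HS^2\geq|t|^2\rho_v,\qquad\rho_v=(\beta_{uv}-\gamma_{uv})_+,
$$
where
$$
\beta_{uv}=\tr\big((LPL^*)_{vv}\,b_\ell^*\,(K^*\hat QK)_{uu}\,b_\ell\big),\qquad\gamma_{uv}=C\|(LPK)_{vu}\|\,\|(L\hat QK)_{vu}\|.
$$
Both $\max_v\beta_{uv}$ and $\sum_v\gamma_{uv}$ are at most $C\tau^4$. Given $X$, the coordinates of $g$ are independent. Subtract a conditionally independent copy of $g$. The coordinates of the difference are symmetric, and by \eqref{eq:nd1} each has modulus at least $c_0/\sqrt n$ with probability at least $c_0\varepsilon/2$. Since $D$ is real linear, Khintchine's inequality in Hilbert space gives
$$
\dE\big(\|D(g)\|_\HS\mid X\big)\geq\frac c{\sqrt n}\,\dE\big(\sqrt S\mid X\big),\qquad S=\sum_{v\neq u}\chi_v\rho_v,
$$
where the $\chi_v$ are independent Bernoulli variables of mean $c_0\varepsilon/2$. The conditional variance of $S$ is at most $\max_v\rho_v$ times its conditional mean, so $\dE(\sqrt S\mid X)\geq\dE(S\mid X)^{1/2}-C\tau^2$. With $\beta_u=\frac1n\sum_v\beta_{uv}$, we get
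$$
\dE\|D(g)\|_\HS\geq c\sqrt\varepsilon\,\dE\sqrt{\beta_u}-C\tau^2/\sqrt n.
$$
Comparing with \eqref{eq:up} and using $\beta_u\leq C\tau^4$, we find $\dE\beta_u\leq\tau^C\eta^c$.

Now $\langle LPL^*\rangle\geq\tau^{-2}\langle P\rangle$ and $\langle K^*\hat QK\rangle\geq\tau^{-2}\langle\hat Q\rangle$. Averaging over $u$ thus bounds $\dE\tr(\langle P\rangle b_\ell^*\langle\hat Q\rangle b_\ell)$ by $\tau^C\eta^c$. Changing one row changes the contractions $P$ and $\hat Q$ by matrices of bounded rank. By the Efron--Stein inequality, the entries of $\langle P\rangle$ and $\langle\hat Q\rangle$ have variance at most $C/n\leq C\eta^2$. This proves \eqref{eq:orth}.

\emph{Step 2.} Put $\nn{A}_r=(\frac1n\dE\tr|A|^r)^{1/r}$. We prove by induction on $\dim V$ that, if $B$ is a random $kn\times kn$ contraction with range in $V\otimes\dC^n$ and $\eta\geq n^{-1/2}$, then
\begin{equation}\label{eq:ind}
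\nn{RB}_1\leq\eta^2\quad\Longrightarrow\quad\nn{B}_2\leq\tau^C\eta^c.
\end{equation}
We may assume $V\neq0$ and $\eta\leq1$. Since $\|(R_V^*R_V+\eta^2)^{-1}R_V^*\|\leq1/\eta$, we have $\nn{(I-P)B}_1\leq\eta$. Hence $\nn{(I-P)B}_2\leq\eta^{1/2}$.

Suppose first that $e^*\bar Pe\leq\eta^{c_1}$ for some unit vector $e\in V$. Then $B_1=(ee^*\otimes I)B$ satisfies $\nn{B_1}_2\leq2\eta^{c_1/2}$. The contraction $B-B_1$ has range in $(V\cap e^\perp)\otimes\dC^n$, and
$$
\nn{R(B-B_1)}_1\leq\eta^2+\nn{R}_2\nn{B_1}_2\leq\tau^C\eta^{c_1/2}.
$$
The induction hypothesis gives \eqref{eq:ind}.

Otherwise $\bar P\geq\eta^{c_1}I$, and \eqref{eq:orth} gives $\nn{Q^{1/2}\Pi(b_\ell\otimes I)}_2^2\leq\tau^C\eta^{c_1}$ for $\ell\in\cL$. The identity
$$
Q^{1/2}\Pi(b_0\otimes I)=Q^{1/2}R_V-\sum_{\ell\in\cL}Q^{1/2}\Pi(b_\ell\otimes I)(I\otimes Y_\ell)
$$
bounds its left side by $\tau^C\eta^c$ in $\nn{\cdot}_1$, hence also in $\nn{\cdot}_2$ since its operator norm is bounded. Thus $\nn{Q^{1/2}\Psi_V}_2\leq\tau^C\eta^c$. By assumption $\Psi_V\Psi_V^*\geq\sigma^2\Pi_0$ for a projection $\Pi_0$ of rank $n\dim V$. If $\Pi$ has $N'$ rows, then
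$$
\tr P=\tr Q+n\dim V-N'\leq\tr(Q\Pi_0)\leq\sigma^{-2}\tr(Q\Psi_V\Psi_V^*).
$$
Therefore $\nn{PB}_2\leq\tau^C\eta^c$, and \eqref{eq:ind} follows again.

\emph{Step 3.} Apply \eqref{eq:ind} with $V=\dC^k$ to the spectral projection $B$ of $R^*R$ on $[0,\eta^2]$, for which $\nn{RB}_1\leq k\eta$. We obtain $\dE N(R,\eta)\leq n\tau^C(\eta+1/n)^c$. In the general case, clip the singular values of $M_\ell$ to $[0,\tau]$ and those of $K_\ell,L_\ell$ to $[1/\tau,\tau]$. By (H) this changes $R$ by a matrix of rank at most $Cn\tau^{-\alpha}$. When $\eta+1/n\leq1$, it suffices to take $\tau=2(\eta+1/n)^{-c'}$ with $c'$ small. Otherwise there is nothing to prove.
\end{proof}

\subsection{Delocalization}

We first record a quantitative version of Odlyzko's lemma \cite{Od}.

\begin{lem}[Distance to a subspace]\label{le:dist}
Let $\xi\in\dC^m$ have independent coordinates satisfying \eqref{eq:nd1}, and let $F$ be a subspace of dimension at most $m/2$. Then $\dP(\dist(\xi,F)\leq c_0/\sqrt m)\leq(1-c_0)^{m/2}$.
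\end{lem}

\begin{proof}
Write $F$ as the kernel of an $r\times m$ matrix $A$ of rank $r\geq m/2$. Multiply $A$ by the inverse of an $r\times r$ submatrix with determinant of maximal modulus. Then $A$ contains $I_r$ and, by Cramer's rule, its entries have modulus at most $1$. On our event all the coordinates of $A\xi$ have modulus at most $c_0$. Given the $m-r$ remaining coordinates of $\xi$, these are $r$ independent events of probability at most $1-c_0$.
\end{proof}

Let $T$ be a direct sum of irreducible pencils, of total size $k$. A linear form $\phi$ on $\dC^k$ is \emph{cyclic} if its kernel contains no non-zero invariant subspace. For $x\in\dC^k\otimes\dC^n$ we write $\phi(x)=(\phi\otimes I)x\in\dC^n$. The following is a weak form, for pencils, of the no-gaps delocalization of Rudelson and Vershynin \cite{RV}.

\begin{prop}[Delocalization]\label{pr:deloc}
Let $T$ be as above, let $\phi$ be cyclic and let $0<\varepsilon\leq1$. There is $\kappa>0$, depending only on $k,\varepsilon,c_0$, with the following property. Fix a letter $\ell$, a set $J\subset\{1,\dots,n\}$ with $|J|\geq\varepsilon n$, and a subspace $E\subset\dC^n$ with $\dim E\leq\sqrt n$. Then w.o.p., with constants independent of $J$ and $E$, every $x$ with $Tx\in\dC^k\otimes E$ satisfies
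$$
\#\big\{v\in J:|(L_\ell\phi(x))_v|\geq n^{-C}\|x\|\big\}\geq\kappa n.
$$
\end{prop}

\begin{proof}
Put $\theta=\varepsilon/(k+1)$, and choose $\kappa\leq\theta/30$ such that $(e/\kappa)^\kappa<(1-c_0)^{-\theta/5}$. Fix a letter $j\in\cL$, a set $U'$ of at most $\kappa n$ indices, and a set $U$ of $\lfloor\theta n/2\rfloor$ indices disjoint from $U'$. Let $Z$ be the $U\times U'$ block of $X_j$, padded with zeros. Then
\begin{equation}\label{eq:block}
T=T^0+n^{-1/2}\big(a_j\otimes K_jZL_j+a_{j^*}\otimes L_j^*Z^*K_j^*\big),
\end{equation}
where $T^0$ is independent of $Z$. Let $\pi_1,\pi_2$ be the orthogonal projections onto
$$
H_1=(K_j\dC^U+L_j^*\dC^{U'})^\perp,\qquad H_2=H_1\cap L_\ell^*\dC^J.
$$
The map $Rx=((I\otimes\pi_1)Tx,\pi_2\phi(x))$, with values in $(\dC^k\otimes H_1)\oplus H_2$, does not depend on $Z$.

This map has the form considered in Proposition \ref{pr:int}, with $k'=k+1$. Let us check the hypothesis. For $V\neq0$ consider
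$$
\psi_V:(x_{\ell'})\in V^{\cL_0}\longmapsto\Big(x_0+\sum_{\ell'\in\cL}a_{\ell'}x_{\ell'},\ \phi(x_0)\Big).
$$
Its rank exceeds $\dim V$. This is clear if $V$ is not invariant. If $V$ is invariant, it is a sum of irreducible subspaces, so $\sum a_{\ell'}V=V$; as $\phi$ does not vanish on $V$, the range is $V\oplus\dC$. By compactness, $\psi_V$ has $\dim V+1$ singular values at least $\sigma$, for some $\sigma\in(0,1]$ independent of $V$. Its first component alone has $\dim V$ singular values at least $1$. Splitting $H_1$ into $H_2$ and its orthogonal complement, we see that the number of singular values of $\Psi_V$ which are at least $\sigma$ is not smaller than
$$
\dim V\dim H_1+\dim H_2\geq(1-\theta)n\dim V+(\varepsilon-\theta)n\geq n\dim V.
$$
By Proposition \ref{pr:int} and \eqref{eq:conc}, we have $N(R,1/n)\leq\kappa n$ with probability at least $1-e^{-cn}$. We condition on the entries outside $Z$ and assume this bound.

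Let $S\subset J$ with $|S|\leq\kappa n$, and put $F_S=(\dC^k\otimes\pi_1E)\oplus\pi_2L_\ell^{-1}\dC^S$. Let $R^\sharp$ be the pseudo-inverse of $R$ restricted to the singular values larger than $1/n$. Let $W_S$ be the sum of $R^\sharp F_S$ and of the spectral subspace of $|R|$ on $[0,1/n]$. For $n\gg1$, $\dim W_S\leq3\kappa n$. For $1\leq r\leq k$, denote by a superscript $r$ the $r$-th component in $\dC^k\otimes\dC^n$, and let $F_{S,r}$ be the restriction to $U$ of
$$
K_j^{-1}\big(E+(T^0W_S)^r+L_j^*\dC^{U'}\big).
$$
This space has dimension at most $5\kappa n$ and does not depend on $Z$. Apply Lemma \ref{le:dist} to each column of $Z$ and to the span of $F_{S,r}$ and the other columns. There are at most $(e/\kappa)^{\kappa n}$ sets $S$. Hence, with probability at least $1-e^{-cn}$, for all $S$, $r$ and $w\in\dC^n$,
\begin{equation}\label{eq:trans}
\dist(Zw,F_{S,r})\geq c_0n^{-1/2}\max_{v\in U'}|w_v|.
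\end{equation}
We may assume these events for all $j$ and all $U'$ in a partition of $\{1,\dots,n\}$ into boundedly many sets, together with the polynomial bounds on the norms.

Let now $x$ be a unit vector with $Tx\in\dC^k\otimes E$, and suppose that $|(L_\ell\phi(x))_v|\leq t$ for all $v\in J\setminus S$, where $|S|\leq\kappa n$. Since $\pi_2L_\ell^{-1}$ vanishes on vectors supported outside $J$, we have $\dist(Rx,F_S)\leq n^Ct$. As $\|R^\sharp\|\leq n$, it follows that $\dist(x,W_S)\leq n^Ct$. By \eqref{eq:block}, the vector $w=L_j((a_j\otimes I)x)^r$ satisfies $\dist(Zw,F_{S,r})\leq n^Ct$. Using \eqref{eq:trans} for all $U'$ and $r$, we get $\|(a_j\otimes I)x\|\leq n^Ct$ for every $j$. The $a_j$ have no common kernel, so $1\leq n^Ct$.
\end{proof}

\subsection{Derivatives of the determinant}\label{ss:der}

In this subsection and the next, $T_1,\dots,T_m$ are irreducible pencils of sizes $k_i\leq k$. We assume that, for $i\neq i'$, none of $T_i,T_i^*,T_i^\top$ is similar to one of $T_{i'},T_{i'}^*,T_{i'}^\top$. We also assume that a letter $\ell$ occurs in all the $T_i$, and that one of the following holds:
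\begin{itemize}
\item[(a)] $\ell^*$ occurs in no $T_i$;
\item[(b)] the off-diagonal entries of $X_\ell$ are not carried by a line;
\item[(c)] $X_{\ell'},M_{\ell'},K_{\ell'},L_{\ell'}$ are real for all the letters $\ell'$ which occur.
\end{itemize}

For each $i$, take one representative of each similarity class among $T_i,T_i^*,T_i^\top$, and let it act on $M_{k_i}(\dC)\otimes\dC^n$ by left multiplication. Let $\cT$ be the direct sum of all these pencils, $k_*$ its size, and $\phi$ the sum of the traces on the summands $M_{k_i}(\dC)$. Pairwise non-similar irreducible tuples generate the whole product of matrix algebras, so $\phi$ is cyclic. We call \emph{$(i,E)$-vector} a vector $L_\ell\phi(x)$, where $x$ is supported on the summands attached to $i$ and $\cT x\in\dC^{k_*}\otimes E$. These vectors form a linear space. Since conjugation preserves traces, the choice of representatives is immaterial.

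Fix a row $u$. Let $\dH$ be the space of vectors $h$ with $h_u=0$, with real coordinates in case (c) and complex coordinates otherwise. We regard it as a real euclidean space. With $\Delta_i$ given by \eqref{eq:Delta} for $T_i$, the function
$$
f_i(h)=f_{i,u}(h)=\det(T_i+\Delta_i(h)),\qquad h\in\dH,
$$
is a polynomial of degree at most $2k$. Its derivatives $D^sf_i$ are symmetric real multilinear forms with complex values, and we use their operator norm. We write $a_{\ell'}$ for the coefficients of $T_i$, and $\adj$ for the adjugate matrix.

\begin{lem}[Structure of the derivatives]\label{le:der}
Let $s\geq1$ and $w_1,\dots,w_{s-1}\in\dH$, and let $E$ be spanned by $K_\ell e_u$ and the $L_\ell^*\bar w_t$. There are $(i,E)$-vectors $\bx,\by$, with $\by=0$ in cases {\rm(a)} and {\rm(c)}, such that
\begin{equation}\label{eq:form}
D^sf_i(0)[w_1,\dots,w_{s-1},w]=w^\top\bx+\overline{w^\top\by},\qquad w\in\dH.
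\end{equation}
When $s=1$, the vector $x$ which defines $\bx$ can be chosen so that $\|x\|\geq c\|\adj(T_i)(a_\ell\otimes K_\ell e_u)\|$.
\end{lem}

\begin{proof}
By interpolation, the left side of \eqref{eq:form} is a real linear combination of forms $Df_i(h)[w]$, with $h$ in the real span of the $w_t$. It is thus enough to consider one such form. Put $A=T_i+\Delta_i(h)$ and
$$
x=\adj(A)(a_\ell\otimes K_\ell e_u),\qquad y=\adj(A^*)(a_{\ell^*}^*\otimes K_\ell e_u),
$$
viewed in $M_{k_i}(\dC)\otimes\dC^n$. Jacobi's formula gives
$$
Df_i(h)[w]=\tr\big(\adj(A)\Delta_i(w)\big)=w^\top L_\ell(\tr\otimes I)x+\overline{w^\top L_\ell(\tr\otimes I)y}.
$$
The ranges of $\Delta_i(h)$ and $\Delta_i(h)^*$ lie in $\dC^{k_i}\otimes E$, so $T_ix$ and $T_i^*y$ lie in $M_{k_i}(\dC)\otimes E$. This settles case (b), and also case (a), where $y=0$.

In case (c), the form equals $w^\top L_\ell(\tr\otimes I)(x+\bar y)$, and $T_i^\top\bar y\in M_{k_i}(\dC)\otimes E$. If $T_i^\top$ is not similar to $T_i$, we place $x$ and $\bar y$ in two distinct summands of $\cT$. Otherwise there is $B$ with $a_{\ell'^*}^\top=Ba_{\ell'}B^{-1}$ for all $\ell'$. Then $\bar y=(B\otimes I)xB^{-1}$ has the same partial trace as $x$, and we use $2x$. The last assertion is read off from these choices at $h=0$.
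\end{proof}

\begin{lem}[Gradient and inverse]\label{le:rows}
There is $\kappa>0$, depending only on $k$ and $c_0$, such that the following holds w.o.p. For every $i$ with $T_i$ invertible, at least $\kappa n$ rows $u$ satisfy
$$
\|Df_{i,u}(0)\|\geq n^{-C}|\det T_i|\,\|T_i^{-1}\|.
$$
\end{lem}

\begin{proof}
Let $y$ be a column of $(T_i^*)^{-1}$ of maximal norm. Then $\|y\|\geq\|T_i^{-1}\|/\sqrt{kn}$, and $T_i^*y\in\dC^{k_i}\otimes e_v$ for some $v$. Fix a unit vector $e$ with $a_\ell e\neq0$. The form $(a_\ell e)^*$ is cyclic for the irreducible pencil $T_i^*$. Apply Proposition \ref{pr:deloc} to this pair, to the letter $\ell^*$, and to the $n$ lines $E=\dC e_v$. Since $L_{\ell^*}=K_\ell^*$, at least $\kappa n$ rows $u$ satisfy
$$
\|T_i^{-1}(a_\ell\otimes K_\ell e_u)\|\geq|(a_\ell e\otimes K_\ell e_u)^*y|\geq n^{-C}\|T_i^{-1}\|.
$$
Next apply Proposition \ref{pr:deloc} to $(\cT,\phi)$, with $E=\dC K_\ell e_u$ and $J=\{v\neq u\}$, for every $u$. With the notation of Lemma \ref{le:der} for $s=1$, it gives $\max_{v\neq u}|\bx_v|\geq n^{-C}\|x\|$. Finally, the norm of the form \eqref{eq:form} is at least $\max_{v\neq u}|\bx_v|$.
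\end{proof}

\subsection{Anti-concentration}

We need a variant of an inequality of Hal\'asz \cite{Hal}.

\begin{lem}[Small balls]\label{le:hal}
Let $Z_v$ be finitely many independent symmetric random vectors in $\dC^m$, and let $r>0$. Suppose that, for every unit vector $\theta\in\dC^m$, at least $\kappa n$ indices $v$ satisfy $\dP(|\theta^\top Z_v|\geq r,\ \|Z_v\|\leq\Lambda)\geq c_0$. Then
$$
\dP\Big(\Big\|\sum_vZ_v\Big\|\leq cr^m\Big)\leq Cn^{-m/2},
$$
where $C,c$ depend only on $m,\kappa,c_0,\Lambda$.
\end{lem}

\begin{proof}
We may multiply the $Z_v$ by independent signs. Reveal $\lceil\kappa n\rceil$ of the $Z_v$ one at a time, keeping a list of fewer than $m$ vectors. At each step, choose $\theta$ which annihilates the list, and reveal a new $Z_v$ which is suitable for $\theta$. Add it to the list if the event in the statement occurs. When the list has $m$ elements, store it and start a new one. With probability at least $1-e^{-cn}$ we store $N\geq cn$ disjoint lists. Each forms a matrix with determinant at least $r^m$ in modulus, hence with smallest singular value at least $r_1=cr^m$.

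Condition on all the $Z_v$, and let $\gamma$ be a standard gaussian vector of $\dC^m\simeq\dR^{2m}$. Put $\gamma_v=\operatorname{Re}(\gamma^*Z_v)/r_1$. By Fourier transform and H\"older's inequality, the probability over the signs that $\Sigma=\sum\pm Z_v$ has norm at most $r_1$ is bounded by
$$
e^{1/2}\,\dE e^{-\|\Sigma\|^2/2r_1^2}=e^{1/2}\,\dE\prod_v\cos\gamma_v\leq e^{1/2}\max_{\text{lists}}\dE\prod_{v\in\text{list}}|\cos\gamma_v|^N.
$$
On a list, $(\gamma_v)$ has covariance at least $I_m$, so it is the sum of a standard gaussian vector and an independent vector. The last expectation is therefore at most $(C/\sqrt N)^m$.
\end{proof}

\begin{prop}[Joint anti-concentration]\label{pr:anti}
In the setting of Subsection \ref{ss:der} there are $C$, and $c>0$ depending only on $k$, such that for $n\gg1$ and every $u$,
$$
\dP\big(0<|f_i(0)|\leq n^{-C}\|Df_i(0)\|\text{ for all }i\leq m\big)\leq n^{-cm}.
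$$
\end{prop}

\begin{proof}
Let $h$ and $h'$ be the changes in row $u$ of $X_\ell/\sqrt n$ under two independent resamplings of all its off-diagonal entries. Resampling preserves the law, so we may replace $0$ by $h$ in the statement. Given $X$, the vectors $h,h'$ are independent and have independent coordinates. For each $1\leq s\leq2k$, fix a partition $J_1,\dots,J_s$ of $\{v\neq u\}$ into sets of size at least $n/3k$. Let $w_t$ be the restriction of $h-h'$ to $J_t$. The $w_t$ are independent of each other and of $X$.

\emph{Step 1.} Fix $s$ and put $\Theta_i=D^sf_i(0)$. We claim that there is $C_1$ such that, for every non-empty $\cI\subset\{1,\dots,m\}$,
\begin{equation}\label{eq:multi}
\dP\big(|\Theta_i[w_1,\dots,w_s]|<n^{-C_1}\|\Theta_i\|\text{ for all }i\in\cI\big)\leq Cn^{-|\cI|/2s}.
\end{equation}
Let $\Theta_i^t$ be the form obtained by fixing the first $t$ arguments to $w_1,\dots,w_t$. Say that $i$ \emph{fails} at step $t$ if $\|\Theta_i^t\|<n^{-C_1/s}\|\Theta_i^{t-1}\|$. On the event in \eqref{eq:multi}, at least $|\cI|/s$ indices fail at the same step. So it suffices to show that all the indices of a given non-empty set $\cI'$ fail at step $t$ with probability at most $Cn^{-|\cI'|/2}$.

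Condition on $X$ and $w_1,\dots,w_{t-1}$. We may assume $\Theta_i^{t-1}\neq0$ for $i\in\cI'$. Fill its last $s-t$ arguments with vectors of the standard real basis of $\dH$, so that the resulting linear form $\lambda_i$ has norm at least $n^{-C}\|\Theta_i^{t-1}\|$. By Lemma \ref{le:der},
$$
\lambda_i(w)=w^\top\bx_i+\overline{w^\top\by_i}
$$
for some $(i,E)$-vectors $\bx_i,\by_i$, with a common space $E$ of bounded dimension. Conjugating and rescaling $\lambda_i$, we may assume $\|\bx_i\|=1\geq\|\by_i\|$. It is then enough that $|\lambda_i(w_t)|\geq n^{-C}$ for one $i\in\cI'$.

The space $E$ belongs to a list of polynomially many spaces determined by $w_1,\dots,w_{t-1}$, and this list is independent of $X$. Outside an event of probability $n^{-m}$, we may thus use the conclusion of Proposition \ref{pr:deloc} for $(\cT,\phi)$, $E$ and $J_t$. Write $\bx_i=L_\ell\phi(x_i)$. The $x_i$ are orthogonal and have norm at least $n^{-C}$. Hence, for every unit vector $\theta\in\dC^{\cI'}$, the vector $\sum_i\theta_i\bx_i$ has at least $cn$ coordinates in $J_t$ of modulus at least $n^{-C}$. Now
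$$
\sqrt n\,(\lambda_i(w_t))_{i\in\cI'}=\sum_{v\in J_t}Z_v,\qquad Z_v=\big(\delta_v\bx_{i,v}+\overline{\delta_v\by_{i,v}}\big)_{i\in\cI'},
$$
where the $\delta_v$ are independent and satisfy \eqref{eq:nd2}. Recall that $\by_i=0$ except in case (b). So Lemma \ref{le:hal} applies with $r=n^{-C}$, and \eqref{eq:multi} follows.

\emph{Step 2.} We use decoupling, as in \cite{CTV}. Let $\cE$ be the set of $g\in\dH$ such that $\|g\|\leq n^m$ and $0<|f_i(g)|\leq n^{-C_2}\|Df_i(g)\|$ for all $i$. Since $\dP(\|h\|>n^m)\leq2n^{-2m}$, it remains to bound $\dP(h\in\cE)$.

Condition on $X$, and assume that $\cE$ is not empty, so that no $f_i$ is constant. Let $\Lambda$ be a large power of $n$. For each $i$, choose $s_i\in\{1,\dots,2k\}$ which maximizes $\Lambda^s\|D^sf_i(0)\|$. Some value $s$ is taken on a set $\cI$ of at least $m/2k$ indices. For $i\in\cI$ and $\|g\|\leq n^m$, Taylor's formula gives
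$$
\|D^sf_i(g)-\Theta_i\|\leq Cn^{2km}\Lambda^{-1}\|\Theta_i\|,\qquad\|Df_i(g)\|\leq Cn^{2km}\Lambda^{2k}\|\Theta_i\|.
$$
Consider the parallelepiped with vertices $h'+\sum_t\omega_tw_t$, $\omega\in\{0,1\}^s$. By $s$ applications of the Cauchy--Schwarz inequality, all its vertices lie in $\cE$ with conditional probability at least $\dP(h\in\cE\mid X)^{2^s}$. The alternating sum of $f_i$ over the vertices is, up to sign, the average of $D^sf_i(g)[w_1,\dots,w_s]$ over the parallelepiped. When all the vertices lie in $\cE$, we therefore have, for $i\in\cI$,
$$
|\Theta_i[w_1,\dots,w_s]|\leq Cn^{4km}\big(\Lambda^{-1}+n^{-C_2}\Lambda^{2k}\big)\|\Theta_i\|<n^{-C_1}\|\Theta_i\|,
$$
provided that $\Lambda$ and then $C_2$ are chosen large enough. Summing \eqref{eq:multi} over the possible $s$ and $\cI$, and using Jensen's inequality, we get
$$
\dP(h\in\cE)^{4^k}\leq\dE\big(\dP(h\in\cE\mid X)^{4^k}\big)\leq Cn^{-m/8k^2}.\qedhere
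$$
\end{proof}

\subsection{End of proof of Theorem \ref{th:small}}

\begin{thm}[Smallest singular value of pencils]\label{th:pencil}
Let $T_1,\dots,T_m$ be pencils of size at most $k$ which satisfy {\rm(R)}, no two of which have similar factors. There are $C$, and $c>0$ depending only on $k,d,c_0$, such that for $n\gg1$
$$
\dP\Big(\max_{i\leq m}s_{\min}(T_i)<n^{-C}\Big)\leq n^{-cm}.
$$
\end{thm}

\begin{proof}
We first bound the part of this event on which all the $T_i$ are invertible. Inverting a block triangular matrix, we have w.o.p.\ $\|T_i^{-1}\|\leq n^C(1+\max_B\|B^{-1}\|)^k$, where $B$ runs over the factors of $T_i$. By a union bound, we may assume that the $T_i$ are irreducible and pairwise non-similar.

The maps $T\mapsto T^*$ and $T\mapsto T^\top$ induce commuting involutions of the similarity classes, so at least $m/4$ of the pencils lie in distinct orbits. By (R), each pencil has a letter for which (a), (b) or (c) holds. We may therefore retain $m'\geq m/24d$ pencils which satisfy the assumptions of Subsection \ref{ss:der}.

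Suppose that all of them have $\|T_i^{-1}\|>n^C$, with $C$ large. By Lemma \ref{le:rows}, outside an event of probability $n^{-m}$, there are at least $\kappa nm'$ pairs $(i,u)$ such that
$$
0<|f_{i,u}(0)|\leq n^{-C/2}\|Df_{i,u}(0)\|.
$$
Then at least $\kappa n/2$ rows $u$ belong to at least $\kappa m'/2$ such pairs. Apply Proposition \ref{pr:anti} to each subfamily of at least $\kappa m'/2$ pencils. By Markov's inequality, the probability of this event is at most $(2/\kappa)2^{m'}n^{-c\kappa m'/2}$, as required.

To remove the invertibility assumption, replace $(M_j,K_j,L_j)$ by $(tM_j,\sqrt tK_j,\sqrt tL_j)$, with $1/2\leq t\leq1$. This turns $T_i$ into $I+t(T_i-I)$, and the bound just proved is uniform in $t$. For fixed $n$ and a.a.\ $t$, these matrices are a.s.\ invertible. We let $t\to1$ along such values and use Fatou's lemma.
\end{proof}

Theorem \ref{th:small} follows by applying this to the pencils $T_{z_i}$ of Lemma \ref{le:lin}. Indeed, given $z_1,\dots,z_{i-1}$, the condition on the factors excludes only finitely many values of $z_i$.\qed

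\section{Proof of Theorem \ref{th:main}}

\subsection{Convergence of singular values}

We use asymptotic freeness in the following form.

\begin{thm}[Asymptotic freeness, {\cite[Theorem 5.4.5]{AGZ}}]\label{th:free}
Consider independent Wigner matrices whose entries are centered, have variance $1$ and have all their moments finite. Consider also deterministic matrices with bounded norms which converge in $*$-distribution. After division of the Wigner matrices by $\sqrt n$, the expected joint $*$-moments converge to those of a free semicircular family which is free from the limit of the deterministic matrices.
\end{thm}

\begin{lem}[Singular values of a polynomial]\label{le:sv}
For every polynomial $q$, the measures $\dE\nu_{q(Y)}$ and $\nu_{q(\sY)}$ give mass at most $Ct^{-c}$ to $(t,\infty)$, and $\dE\nu_{q(Y)}-\nu_{q(\sY)}\weak0$.
\end{lem}

\begin{proof}
Clip the singular values of $M_\ell,K_\ell,L_\ell$ and $X_\ell/\sqrt n$ at $\tau\geq2$. By (H) and the second moment of the entries, the expected rank of the change is at most $Cn\tau^{-c}$. So $q(Y)$ differs from a matrix of norm at most $\tau^C$ by a matrix of expected rank at most $Cn\tau^{-c}$. The same holds in the free model, the normalized rank being replaced by the trace of the range projection. This proves the tail bounds. It also allows us to assume that the deterministic matrices have bounded norms.

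Given $\varepsilon>0$, write $X_j=X_j'+X_j''$, where $X_j'$ is of the same kind as $X_j$, with bounded centered entries of variance $1$, and $\dE\|X_j''\|_\HS^2\leq\varepsilon^2n^2$ for $n\gg1$. In expectation, $X_j''/\sqrt n$ has at most $\varepsilon n$ singular values above $\sqrt\varepsilon$. Hence replacing $X$ by $X'$ changes $q(Y)$ by a matrix of norm at most $\tau^C\sqrt\varepsilon$ plus a matrix of expected rank at most $Cn(\varepsilon+\tau^{-2})$. Letting $\varepsilon\to0$ and then $\tau\to\infty$, we may assume that the entries are bounded.

Along a subsequence, we may assume that the deterministic matrices converge in $*$-distribution. Complete each $X_j$ to a Wigner matrix of size $2n$, of which it is the upper right block if it is i.i.d.\ and the upper left block if it is Wigner. Apply Theorem \ref{th:free} in size $2n$, with the $2\times2$ matrix units among the deterministic matrices. It shows that the expected $*$-moments of $Y$ have limits which do not depend on the laws of the entries. A Ginibre matrix is $(W+iW')/\sqrt2$ for independent GUE matrices $W,W'$. So Theorem \ref{th:free} in size $n$ identifies these limits with the limits of the $*$-moments of $\sY$. The limiting singular value law has compact support, and the method of moments concludes the proof.
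\end{proof}

\subsection{Uniform integrability}

\begin{lem}[Logarithmic determinant]\label{le:log}
For every polynomial $q$, the integrals $\int\ln^+x\,d\nu_{q(\sY)}$ and, a.s., $\int\ln^+x\,d\nu_{q(Y)}$ are bounded in $n$. If $q(0)\neq0$, then a.s., along the integers $n$ for which $s_n(q(Y))\geq n^{-\ln n}$, the integral $\int|\ln x|\,d\nu_{q(Y)}$ is bounded and
$$
\int\ln x\,d\nu_{q(Y)}-\int\ln x\,d\nu_{q(\sY)}\longrightarrow0.
$$
\end{lem}

\begin{proof}
Let $\varphi_n$ be the logarithm clipped to $[-\ln^2n,\ln^2n]$. By \eqref{eq:conc} and the Borel--Cantelli lemma, the integrals of $\varphi_n$, $\varphi_n^+$ and $|\varphi_n|$ against $\nu_{q(Y)}$ are a.s.\ within $o(1)$ of their expectations. Also, a.s.\ $\|q(Y)\|\leq n^{\ln n}$ for $n\gg1$. The first assertion thus follows from the tail bounds of Lemma \ref{le:sv}.

If $q(0)\neq0$, Lemma \ref{le:lin} and Proposition \ref{pr:int} give
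$$
\dE\nu_{q(Y)}([0,\eta])\leq C(\eta+1/n)^c.
$$
Fix $n$ and tensor the deterministic matrices with $I_N$. This changes neither the constants in (H) nor the distribution of $\sY$. Letting $N\to\infty$ in the last bound and using Lemma \ref{le:sv}, we get $\nu_{q(\sY)}([0,\eta))\leq C\eta^c$.

Consequently, replacing $\varphi_n$ by the logarithm clipped to $[-\ln\tau,\ln\tau]$ changes its integral against $\dE\nu_{q(Y)}$ by at most $C\tau^{-c}+Cn^{-c}\ln^2n$. The same clipping changes $\int\ln x\,d\nu_{q(\sY)}$ by at most $C\tau^{-c}$. By Lemma \ref{le:sv}, it follows that $\int\varphi_n\,d\dE\nu_{q(Y)}-\int\ln x\,d\nu_{q(\sY)}\to0$, and $\int|\varphi_n|\,d\dE\nu_{q(Y)}$ is bounded. Finally, along the stated integers, $\varphi_n$ eventually coincides with the logarithm on the support of $\nu_{q(Y)}$.
\end{proof}

\subsection{End of proof of Theorem \ref{th:main}}\label{ss:end}

We follow Girko's hermitization. Let $U_n$ and $U_n'$ be the potentials \eqref{eq:brown} of $\mu_{p(Y)}$ and $\mu_{p(\sY)}$, and put
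$$
B_n=\{z\in\dC:s_n(p(Y)-z)<n^{-\ln n}\}.
$$
Choose $m$ with $cm\geq2$ in Theorem \ref{th:small}. By the Borel--Cantelli lemma and Fubini's theorem, a.s., a.a.\ points of $\dC^m$ belong to only finitely many of the sets $B_n^m$. By dominated convergence, the $m$-th power of the area of $B_n$ inside any disc tends to $0$, and hence so does this area. By Lemma \ref{le:log} and Fubini's theorem, a.s., $(U_n-U_n')\mathbf 1_{\dC\setminus B_n}\to0$ almost everywhere. Thus a.s.\ $U_n-U_n'\to0$ locally in measure.

Weyl's inequality $\int\ln^+|\lambda|\,d\mu_A\leq\int\ln^+x\,d\nu_A$ holds for matrices and for operators \cite{Brown}. By Lemma \ref{le:log}, the integrals of $\ln^+|\lambda|$ against $\mu_{p(Y)}$ and $\mu_{p(\sY)}$ are therefore a.s.\ bounded. So both sequences of measures are tight. Moreover, on a fixed disc, the $L^2$ norm of $z\mapsto\ln|z-\lambda|$ is at most $C(1+\ln^+|\lambda|)$, so $U_n$ and $U_n'$ are locally bounded in $L^2$. It follows that $U_n-U_n'\to0$ locally in $L^1$. Taking Laplacians, $\mu_{p(Y)}-\mu_{p(\sY)}\to0$ in the sense of distributions. By tightness the convergence is weak.\qed

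\subsection{Proof of the corollaries}

For Corollary \ref{cor:brown}, take $M_j=0$ and $K_j=L_j=I$. If the entries of an i.i.d.\ matrix $X_j$ are carried by a line, this line contains $0$, since they are centered. Then $X_j$ is a real matrix times a phase. We absorb the phase into $p$, which is harmless because the law of a circular element is rotation invariant. Condition (R) now holds, and Theorem \ref{th:main} applies.

For Corollary \ref{cor:quot}, translating the $M_j$ by real scalars preserves (H) and (R), so we may assume $q(0)\neq0$. By Theorem \ref{th:small} with $m=1$, $q(Y)$ is invertible with probability tending to $1$. The potential of $\mu_{q(Y)^{-1}p(Y)}$ at $z$ is
$$
\int\ln x\,d\nu_{p(Y)-zq(Y)}-\int\ln x\,d\nu_{q(Y)}.
$$
For $z\neq p(0)/q(0)$, Theorem \ref{th:small} and Lemma \ref{le:log} show that it differs by $o(1)$, in probability, from the same expression in $\sY$. This also holds for $Y^G$, which always satisfies (R). By the inequalities of Weyl and Horn,
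$$
\int\ln^+|\lambda|\,d\mu_{q(Y)^{-1}p(Y)}\leq\int\ln^+x\,d\nu_{p(Y)}+\int|\ln x|\,d\nu_{q(Y)},
$$
and the right side is bounded in probability. The last paragraph of Subsection \ref{ss:end} then applies, with convergence in probability.\qed

\end{document}
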